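\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MTheorem}{Main Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title[Final Models for Vector Fields]{Final Models for Real Analytic Vector Fields in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a reduced analytic vector field on a real analytic manifold of any dimension can be made elementary by weighted blowing-ups, in such a way that its restriction to each formal center manifold is either zero or a monomial times an elementary vector field with the same property. This proves Panazzolo's conjecture on final models, except for its requirement that certain resonant terms be absent. We show that this requirement cannot be met in general, already in dimension three.
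\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main Result}
An analytic vector field $\chi$ on a real analytic manifold $M$ is \emph{elementary} at $p$ if $\chi(p)\ne0$ or its linear part at $p$ is not nilpotent. It is \emph{reduced} if its components have no common factor at any point.

Panazzolo \cite{P} proved that, for $\dim M=3$, a reduced vector field becomes elementary over any relatively compact open set after finitely many weighted blowing-ups. Such a blowing-up is locally given by $x_i=\tau^{\omega_i}\bar x_i$ for $i\le r$, with $\bar x\in\mathbb S^{r-1}$ and $\tau\ge0$, and produces a manifold with corners. The \emph{strict transform} is the pull-back divided by the largest monomial in the boundary equations which leaves it analytic and tangent to the boundary.

An elementary singularity may still be arbitrarily degenerate along its center manifold. The following recursive notion excludes this.

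\begin{Definition}\label{def-model}
Let $D$ be a union of coordinate hyperplanes in $\RR^n$. A formal vector field $\eta$ tangent to $D$ is a \emph{resonant final model} if it is a unit times a coordinate vector field, or if the coordinates split as $(x_+,x_-,x_I,x_0)$, with at least one coordinate outside $x_0$, so that
$$
\eta=\sum_{*\in\{+,-,I\}}(J_*x_*+R_*)\frac{\partial}{\partial x_*}+R_0\frac{\partial}{\partial x_0}
$$
and the following hold, where $W_*$ denotes the subspace with coordinates $x_*$.
\begin{enumerate}[(i)]
\item The eigenvalues of $J_+$, $J_-$, $J_I$ are nonzero, with positive, negative and zero real parts respectively.
\item All $R_*$ have order at least two, and $\eta$ commutes with the semisimple part of its linear part.
\item The zero set of $\eta$ is a union of coordinate subspaces of $W_0$.
\item The restriction $\eta|_{W_0}$ is zero, or is a monomial in the equations of $D$ times a resonant final model on $W_0$.
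\end{enumerate}
The divisor on $W_0$ is cut out by the components of $D$ which do not contain $W_0$.
\end{Definition}

\begin{MTheorem}
Let $\chi$ be a reduced analytic vector field on a second countable real analytic manifold $M$ of any dimension, without boundary. There exist a manifold with corners $\widetilde M$ and a proper analytic map $\Phi:\widetilde M\to M$ such that:
\begin{enumerate}[(a)]
\item over each relatively compact open set, $\Phi$ is a finite sequence of weighted blowing-ups with smooth centers, which lie over the zeros of $\chi$ and are invariant under its pull-back;
\item at every point of $\widetilde M$, the strict transform of $\chi$ is a resonant final model in suitable formal coordinates, with $D=\partial\widetilde M$.
\end{enumerate}
Moreover, over a given relatively compact open set, elementary singularities can be reached using only centers contained in the nonelementary sets of the successive strict transforms.
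\end{MTheorem}

For $\dim M=3$, the last sentence is the Main Theorem of \cite{P}. Assertion (b) answers the conjecture of \cite[Appendix C]{P}, which predicts a reduction to \emph{final models} in every dimension. In those models, the commutation in (ii) is replaced by the identities
\begin{equation}\label{six}
\begin{gathered}
R_+|_{x_+=0}=0,\qquad R_-|_{x_-=0}=0,\qquad R_I|_{x_I=0}=0,\\
R_0|_{x_-=x_0=0}=0,\qquad R_0|_{x_+=x_0=0}=0,\qquad R_0|_{x_I=x_0=0}=0.
\end{gathered}
\end{equation}
All their other requirements follow from Definition~\ref{def-model}. Condition (ii) gives the first two identities and the invariance of $W_+$, $W_-$ and $W_0$. The other four identities forbid certain resonant monomials. We do not obtain them, nor the invariance of $W_I$. In fact the last one is unattainable (Proposition~\ref{prop-example}), so the conjecture is false as printed.

\subsection{Previous Works}
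The planar case is due to Seidenberg \cite{S}. In dimension three, \cite{P} was followed by the theorem of Cano, Roche and Spivakovsky \cite{CRS}, the orbifold resolution of McQuillan and Panazzolo \cite{MP}, and the work of Rebelo and Reis \cite{RR}. The foliation induced on a formal center manifold in a threefold is studied by McQuillan \cite{Mc}.

In higher dimension, \cite{ABTW} treats Darboux integrable foliations, and \cite{BS} treats pull-backs of foliations which are already resolved or live in dimension at most three. We refer to \cite{CS} for a recent survey.

We borrow several ideas. The induction by hypersurfaces of maximal contact comes from Hironaka \cite{H}, and the passage to completions at generic points from Hironaka and Temkin \cite{T}. Weighted centers are handled as in \cite{ATW}. Lemma~\ref{lem-words} adapts the privileged coordinates of sub-Riemannian geometry \cite{Be} and the weightings attached to Lie filtrations by Loizides and Meinrenken \cite{LM}. No resolution theorem is used.

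\subsection{Overview of the Paper}
Sections~\ref{sect-data}--\ref{sect-global} resolve \emph{marked data}: vector fields and ideals whose weighted orders are bounded below by prescribed numbers. We lower the dimension whenever the data produce a function and a vector field of opposite orders which act as $x$ and $\partial/\partial x$. Such a pair need not exist, as happens for $x^2\partial/\partial x$. In that case we construct a formal ideal whose principalization makes a pair appear.

Section~\ref{sect-final} treats center manifolds. They may diverge, and each blowing-up inside one of them creates new ones, possibly of larger dimension. Over the completion at a generic point of the bad set, they become the components of the fixed locus of a torus. We resolve them by induction on the dimension. The normal weights are chosen so that each new component lies in more boundary divisors, or lies in equally many and has smaller dimension. The procedure is not claimed to be functorial.

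\subsection{An Example}
\begin{Proposition}\label{prop-example}
No finite sequence of weighted blowing-ups of a neighborhood of $0\in\RR^3$ transforms
$$
\chi=x\frac{\partial}{\partial x}-y\frac{\partial}{\partial y}+xy\frac{\partial}{\partial z}
$$
into a line field which has, at every point, a final model satisfying \eqref{six}.
\end{Proposition}
\begin{proof}
Suppose that such a sequence exists, and keep the names $x,y,z$ for the pull-backs. Let $E$ be the semianalytic set of points of $\{x=0\}$ in the closure of $\{y=0,\ x>0\}$. By properness and surjectivity, $z(E)$ contains an interval. Stratifying $E$, we find an analytic arc $\gamma\subset E$, parametrized by $z$, along which $xy$ has constant order.

Fix $p\in\gamma$ and a local generator $\eta$ of the line field. The germ $x$ has a real irreducible factor $f$. By the definition of $E$, the germ $y$ has a real irreducible factor $g$ not dividing $x$. Both vanish on $\gamma$, since the order of $xy$ is constant. As $\eta(xy)=0$, both define invariant surfaces, so $\gamma$ is invariant. Since $\eta(z)=y\,\eta(x)$, the field $\eta$ vanishes on $\gamma$.

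Write its semisimple part as $\alpha u\partial_u+\beta v\partial_v\ne0$ in complex formal coordinates $(u,v,t)$ with $\gamma=\{u=v=0\}$. The first integral $xy$ is a series in $t$ and a single monomial in $u,v$. Having constant order along $\gamma$, it is a unit times a monomial in $u,v$. Thus $f,g$ are $u,v$ up to units and order, and $\alpha,\beta$ are real, nonzero and of opposite signs.

Absorbing units, we obtain real coordinates $(u,v,z)$ with $x=\pm u^i$ and $y=\pm u^jv^l$, where $i,l>0$. Up to a unit,
$$
\eta=\alpha'u\partial_u+\beta'v\partial_v\pm u^{i+j}v^l\partial_z,\qquad (i+j)\alpha'+l\beta'=0.
$$
There is no variable $x_I$, so the last identity of \eqref{six} gives an invariant formal surface $z=z(p)+\phi(u,v)$. Then $(\alpha'u\partial_u+\beta'v\partial_v)\phi=\pm u^{i+j}v^l$. But this monomial has coefficient zero on the left.
\end{proof}

\subsection{Notations and Standard Facts}
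All rings contain $\QQ$. A formal vector field $\eta$ vanishing at the origin has a Jordan decomposition $\eta_s+\eta_n$. Invariant ideals and first integrals of $\eta$ are such for $\eta_s$. The \emph{center manifold} is the zero scheme of $\eta_s$. It is the only invariant formal submanifold whose tangent space is the generalized kernel of the linear part. We also use the following results.
\begin{itemize}
\item (Chevalley) If $E_m$ is a decreasing sequence of submodules of a finite module $E$ over a complete Noetherian local ring, then for each $r$ we have $E_m\subset\bigcap_jE_j+\fm^rE$ for large $m$.
\item (Maclagan \cite{Mac}) Every infinite sequence of monomial ideals in $n$ variables has an infinite weakly decreasing subsequence.
\item (Jacobian criterion \cite[\S40]{Mat}) Let $R\supset\kappa$ be a regular local ring with regular parameters $x_i$ and completion $\kappa[[x]]$, stable under the $\partial/\partial x_i$. For a prime $\mathfrak p$ of height $h$, the matrix $(\partial f/\partial x_i)_{f\in\mathfrak p}$ has rank $h$ modulo $\mathfrak p$.
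\end{itemize}

\section{Blowing-up and Marked Data}\label{sect-data}
We work algebraically until subsection~\ref{subsect-real}.

\subsection{Spaces}
A \emph{chart} of a stack is an affine scheme \'etale over it.

\begin{Definition}
A \emph{space of dimension $n$} is a regular Noetherian Deligne--Mumford stack $X$, with a simple normal crossings divisor $D$ (the \emph{boundary}) and a locally free sheaf $T$ of derivations (the \emph{vector fields}) of rank $n$, closed under brackets, such that:
\begin{enumerate}[(i)]
\item $X$ is covered by open substacks of the form $[\Spec A/\mathbb G_m^r]$;
\item at each point of a chart, any regular system of parameters extends to \emph{coordinates}, that is, to functions $x_1,\dots,x_n$ having a dual basis $\partial/\partial x_i$ in $T$.
\end{enumerate}
A vector field is \emph{logarithmic} if it is tangent to $D$.
\end{Definition}

Smooth varieties are spaces. So are open substacks of spaces, and products of spaces with an affine space. A regular closed substack having normal crossings with $D$ is a space, with the restrictions of the tangent fields and the traces of the boundary components not containing it. Localizations and completions of local rings of charts are spaces, by the Jacobian criterion. These two operations do not change $n$, which need not be the Krull dimension.

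Each point $p$ has a neighborhood $[\Spec R/\mu]$, where $R$ is graded by the character group of a finite diagonalizable group $\mu$, and all elements of nonzero degree vanish at $p$. Indeed, in (i), the degrees of the homogeneous elements not vanishing at $p$ generate a subgroup of finite index in $\ZZ^r$. After shrinking, a basis of it consists of the degrees of units $u_1,\dots,u_r$, and we take $R=A/(u_i-1)$. We call $\Spec R$ a \emph{graded chart}, and put $\widehat X_p=[\Spec\widehat R_p/\mu]$.

At a geometric point $p$ with field $k$, the \emph{Taylor expansion}
$$
f\longmapsto\sum_\alpha\frac{\partial^\alpha f(p)}{\alpha!}\,t^\alpha\in k[[t_1,\dots,t_n]]
$$
sends a regular system of parameters to part of a coordinate system. It is therefore faithfully flat on the local ring and preserves orders. Vector fields become $k$-linear derivations. All formal statements at $p$ refer to this expansion.

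\subsection{Weightings and Centers}
A \emph{weighting} at $p$ is a valuation of $k[[t]]$ of the form
$$
v\Big(\sum a_\alpha x^\alpha\Big)=\min\{\langle w,\alpha\rangle\mid a_\alpha\ne0\},\qquad w\in\RR_{\ge0}^n,
$$
in formal coordinates $x$ which include equations of the boundary components through $p$. Such coordinates are \emph{adapted}. For an operator $P$, we write $v(P)\ge a$ if $v(Pf)\ge v(f)+a$ for all $f$.

\begin{Lemma}\label{lem-coord}
Let $v$ be a weighting with weights $w_i$.
\begin{enumerate}[(i)]
\item If $x'$ is a coordinate system with $v(x_i')\ge w_i$, then $v$ is given by the same formula in $x'$.
\item Let simultaneously diagonalizable logarithmic fields $\sigma$ satisfy $v(\sigma)\ge0$. Then there are adapted coordinates which are eigenfunctions of all of them.
\end{enumerate}
\end{Lemma}
\begin{proof}
The automorphism $x\mapsto x'$ maps each ideal $\{v\ge a\}$ into itself, hence onto itself by Noetherianity. This gives (i). In (ii), these ideals and the boundary ideals are generated by eigenfunctions. Choose an eigenbasis of the cotangent space compatible with their images, lift it to eigenfunctions in the corresponding ideals, and apply (i).
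\end{proof}

A \emph{center} is a family of ideals $(F_a)_{a\in\QQ}$ with irreducible closed support, such that near each point of the support $F_a$ is generated by the monomials of weight at least $a$. Here the coordinates include the boundary equations and have rational weights $w_i\ge0$. A center induces a weighting at each point of its support. By faithful flatness, it is determined by these weightings. It is \emph{invariant} under a vector field if all $F_a$ are.

Choose $\ell\ge1$ such that all $\omega_i=\ell w_i$ are integers. The \emph{blowing-up} is the stack-theoretic Proj of $\bigoplus_{m\ge0}F_{m/\ell}$. It is proper over $X$ and has the charts
\begin{equation}\label{chart}
x_r=s^{\omega_r},\qquad x_i=s^{\omega_i}x_i'\quad(i\ne r),
\end{equation}
one for each $r$ with $\omega_r>0$. It is a space of dimension $n$, whose boundary is the strict transform of $D$ together with $\{s=0\}$.

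Write $S^a=s^{\ell a}$ when $\ell a\in\ZZ$. By \eqref{chart}, if a field $\theta$ has $v(\theta)\ge a$ along the center, then $S^{-a}\theta$ is regular and tangent to $\{s=0\}$. We allow \emph{trivial} centers, with all weights zero. Blowing up a trivial center deletes a connected component.

\subsection{Marked Data}
\begin{Definition}
A \emph{marked datum} on $X$ consists of finitely many coherent modules $\cL_j$ of logarithmic fields with marks $d_j\in\QQ$, finitely many ideals $\cI_j$ with marks $e_j\in\QQ_{>0}$, a \emph{bound} $c\in\QQ_{>0}$, and a common denominator $N$ of these numbers. A weighting $v$ is \emph{admissible} if
\begin{equation}\label{adm}
v(\cL_j)\ge d_j,\quad v(\cI_j)\ge e_j,\quad v(T(-\log D))\ge-c,\quad v(T)\ge-2c.
\end{equation}
We denote by $\Sigma$, or $\Sigma_c$, the set of points having an admissible weighting.
\end{Definition}

The last two inequalities say that boundary coordinates have weight at most $2c$, and the others at most $c$. The gap between these bounds will keep hypersurfaces of maximal contact in normal crossings with $D$.

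A center is admissible if its weightings are. We blow it up with $\ell$ divisible by $N$, and transform the datum into $S^{-d_j}\cL_j$, $S^{-e_j}\cI_j$, with the same marks and bound. A \emph{model} $Y\to X$ is a finite sequence of such blowing-ups. Clearly $\Sigma(Y)$ lies over $\Sigma(X)$.

On a model, $S^a$ denotes the product of the pull-backs of the corresponding factors for all the blowing-ups. By induction, if $\theta$ is a field on $X$, then $S^{2c}\theta$ is regular on $Y$ and tangent to the exceptional components. If $\theta$ is logarithmic, so is $S^c\theta$.

\section{Local Theory}\label{sect-local}
\subsection{Words and the Maximal Weighting}
Fix a marked datum, and a chart with equations for the boundary components. In this subsection and the next, we also allow real bounds $c\ge0$.

A \emph{letter} is an operator with an assigned degree. The basic letters are:
\begin{itemize}
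\item multiplication by any function, of degree $0$;
\item multiplication by a section of $\cI_j$, of degree $e_j$;
\item a section of $\cL_j$, of degree $d_j$;
\item any logarithmic field, of degree $-c$, and any field, of degree $-2c$.
\end{itemize}
We close this family under two rules, both preserving the degree. A logarithmic letter $\theta$ and a boundary equation $s$ give the letter $\theta(s)/s$. A letter $P$ and a section $h$ of a module of mark zero give the letter $[h,P]$.

A \emph{word} is a product of letters, and its degree is the sum of their degrees. It is \emph{active} if its degree is nonnegative and it contains a letter of positive degree. We shall use three remarks.
\begin{itemize}
\item A valuation satisfying \eqref{adm} satisfies $v(P)\ge\deg P$ for every word $P$.
\item In $P(1)$, the fields of mark zero can be commuted to the right, where they give zero. So $P(1)$ is a sum of terms $P'(1)$, where $P'$ contains no such field and has the same nonzero degrees as $P$.
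\item The module spanned by the words of degree at least $a$, and the one spanned by the active words, are compatible with changes of chart, changes of boundary equations and completion. This follows from Leibniz's rule and the formula $\theta(g)=\sum_i(\partial g/\partial x_i)[\theta,x_i]$.
\end{itemize}

\begin{Lemma}\label{lem-words}
The following conditions are equivalent:
\begin{enumerate}[(a)]
\item $p\in\Sigma_c$;
\item some nonnegative valuation of the local ring at $p$ satisfies \eqref{adm};
\item $P(1)(p)=0$ for every word $P$ of positive degree.
\end{enumerate}
In this case, the formula
$$
v_p(f)=\inf\{-\deg P\mid P\text{ is a word and }P(f)(p)\ne0\}
$$
defines the largest admissible weighting at $p$. In particular, $\Sigma_c$ is closed.
\end{Lemma}
\begin{proof}
The first remark gives (a)$\Rightarrow$(b)$\Rightarrow$(c), and shows that $v_p$ dominates all admissible weightings. Assume (c) and write $v=v_p$. Then $v\ge0$, the sets $\{v\ge a\}$ are ideals of $k[[t]]$, and $v(P)\ge\deg P$ for all letters. It remains to show that $v$ is a weighting.

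Let $L_a$ be the module of formal fields $\theta$ with $v(\theta)\ge a$. We have $[L_a,L_b]\subset L_{a+b}$ and $L_a=\bigcap_{b<a}L_b$. The space of values $L_a(p)$ is zero for $a>0$ and is everything for $a=-2c$. By Chevalley's lemma, $L_b(p)=L_a(p)$ for $b$ slightly less than $a$. So there are $w_i\in[0,2c]$ and $\zeta_i\in L_{-w_i}$ such that, for every $a$, the $\zeta_i(p)$ with $-w_i\ge a$ form a basis of $L_a(p)$.

Put $\zeta^\alpha=\zeta_1^{\alpha_1}\cdots\zeta_n^{\alpha_n}$. By Leibniz's rule, $f\mapsto\sum\zeta^\alpha f(p)x^\alpha/\alpha!$ is a ring isomorphism onto $k[[x]]$. Let $v^*$ be the monomial valuation with weights $w$ in these coordinates. If $\zeta^\alpha f(p)\ne0$, then $v(f)\le\langle w,\alpha\rangle$. Hence $v\le v^*$.

For the converse, let $\theta_i\in L_{a_i}$. We claim that the functional $\theta_1\cdots\theta_m|_p$ is a combination of the $\zeta^\alpha|_p$ with $\langle w,\alpha\rangle\le-\sum a_i$. We argue by induction on $m$. Permuting the factors changes the product by shorter products of the same total degree. The leftmost factor matters only through its value at $p$. So we bring each factor in turn to the left, replace it by a combination of the appropriate $\zeta_i$, and finally sort the factors. This proves the claim.

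Moving functions to the left, a word $P$ is a sum of terms $g\theta_1\cdots\theta_m$ with $v(g)+\sum a_i\ge\deg P$. Only terms with $v(g)=0$ contribute at $p$. The claim now gives $v\ge v^*$.

Finally, let $s$ be a boundary equation vanishing at $p$. As operators, $\theta s=s(\theta+\theta(s)/s)$ for a logarithmic letter, and $\theta s=s\theta+\theta(s)$ for any other field, whose degree is $-2c$. Thus $P(s)$ is a multiple of $s$ plus terms $P'(1)$ with $\deg P'=\deg P+2c$. It follows that $v(s)=2c$. By Lemma~\ref{lem-coord}(i), the boundary equations can replace some coordinates of weight $2c$.
\end{proof}

\subsection{The Least Bound}
\begin{Lemma}\label{lem-least}
If $\Sigma_c\ne\emptyset$, there is a least $c_0\ge0$ with $\Sigma_{c_0}\ne\emptyset$, and it is rational. For a fixed dimension and a fixed list of marks, the possible values of $c_0$ contain no infinite strictly increasing sequence.
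\end{Lemma}
\begin{proof}
By Lemma~\ref{lem-words}(c), $\Sigma_b=\bigcap_{b'>b}\Sigma_{b'}$. So $c_0$ exists by Noetherianity.

Take adapted coordinates $x$ for a weighting with bound $c_0$. Form the monomial ideals generated by the monomials occurring in each $\cL_j(x_i)$ and each $\cI_j$. Admissibility of weights in these coordinates is a finite system of rational linear inequalities in the weights and the bound, read from the generators of these ideals. The least bound allowed by this system is $c_0$, which is therefore rational.

Given an infinite sequence of data, we may assume that the boundary coordinates have the same indices in all terms. By Maclagan's theorem, there are two terms such that each ideal of the earlier contains the corresponding ideal of the later. The weights of the earlier are then admissible for the later, whose least bound cannot be larger.
\end{proof}

\begin{Lemma}\label{lem-pull}
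Let $Y\to X$ be a model.
\begin{enumerate}[(i)]
\item If $P$ is a word on $X$ of degree at least $a\in\frac1N\ZZ$, then $v(S^{-a}P)\ge a$ for every admissible weighting $v$ on $Y$.
\item If $\Sigma_b(X)=\emptyset$ for all $b<c$, the same holds on $Y$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $v$ be admissible on $Y$ with bound $b\le c$, and put $\rho=1+v(S)$. The transformation rules show that the restriction of $v/\rho$ to $X$ satisfies \eqref{adm} with bound $(b+c\,v(S))/\rho$. For $b=c$ this gives (i). For $b<c$ this bound is less than $c$, and Lemma~\ref{lem-words} gives (ii).
\end{proof}

\subsection{Contact Pairs}
\begin{Definition}
Let $X=[\Spec R/\mu]$. A \emph{contact pair} of degree $d\in\frac1N\ZZ_{>0}$ consists of a homogeneous function $x$ and a homogeneous field $\zeta$ with $\zeta(x)=1$, such that:
\begin{enumerate}[(i)]
\item either $d\le c$ and $\zeta$ is logarithmic, or $d=2c$, the hypersurface $H=\{x=0\}$ is a boundary component, and $\zeta$ is tangent to the others;
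\item on every model $Y$, every admissible weighting satisfies $v(x_Y)\ge d$ and $v(\zeta_Y)\ge-d$, where $x_Y=S^{-d}x$ and $\zeta_Y=S^d\zeta$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem-pair}
If $p\in\Sigma$ and $P(1)(p)\ne0$ for an active word $P$, then a neighborhood of $p$ has a contact pair.
\end{Lemma}
\begin{proof}
On a graded chart, we may assume that the letters of $P$ are homogeneous and include no field of degree zero. Letters of positive degree vanish at $p$. So we can delete the functions at the left end of $P$, and the word remains active. It then reads $\zeta P'$, where $\zeta$ is a field of degree $-d<0$ and $\deg P'\ge d$.

Put $x=P'(1)$. Then $\zeta(x)(p)\ne0$, and (ii) holds by Lemma~\ref{lem-pull}. If $\zeta$ is logarithmic near $p$, then $d\le v_p(x)\le c$, and it suffices to divide $\zeta$ by $\zeta(x)$.

Otherwise $d=2c$. Since $v_p(x)\ge2c$, the differential $dx(p)\ne0$ is a combination of differentials of boundary equations. Let $s_1$ be one which occurs. Choose a homogeneous field $\xi$ with $\xi(s_1)=1$, tangent to the other components. We may assume that $\xi(x)$ is a unit. We claim that $(s_1,\xi)$ is a contact pair.

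On a model, $\xi_Y=S^{2c}\xi$ is tangent to every boundary component except the strict transform of $\{s_1=0\}$, and $\xi_Y(x_Y)\equiv\xi(x)$ modulo $x_Y$. For an admissible weighting, the linear part of $x_Y$ involves only boundary coordinates of weight $2c$. One of them must therefore define that strict transform. By induction along the model, this coordinate is $S^{-2c}s_1$ up to a unit. The inequality $v(\xi_Y)\ge-2c$ is part of \eqref{adm}.
\end{proof}

\begin{Lemma}\label{lem-restrict}
Suppose that $X$ has a contact pair. There is a marked datum on the $(n-1)$-dimensional space $H$ such that $Y\mapsto H_Y=\{x_Y=0\}$ identifies the models of $X$ and $H$. Moreover $\Sigma(Y)=\Sigma(H_Y)$, and admissible centers correspond bijectively, compatibly with restriction to open subsets.
\end{Lemma}
\begin{proof}
Expand $f\in\cI_j$ and $\theta\in\cL_j$ formally along $H$, using the flow of $\zeta$:
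$$
f=\sum x^if_i,\qquad\theta=\sum x^i(\theta_i+g_i\zeta).
$$
The coefficients are regular functions and logarithmic fields on $H$, obtained by restricting $\zeta^if/i!$ and $(\operatorname{ad}\zeta)^i\theta/i!$. Give the modules generated by the $f_i$, $\theta_i$, $g_i$ the marks $e_j-id$, $d_j-id$, $d_j+d-id$. Omit functions of mark $\le0$ and fields of mark $\le-c$, which impose no condition on any model. This leaves a finite datum, with the same $c$ and $N$.

We argue by induction along a model, keeping the following description. At a point of $H_Y$, the Taylor ring of $Y$ is $A[[x_Y]]$. Here $A$ is the Taylor ring of $H_Y$, it contains the exceptional equations and the formal first integrals of $\zeta$, and $\zeta_Y=\partial/\partial x_Y$.

An admissible weighting has $v(x_Y\zeta_Y)\ge0$ and $v(x_Y)=d$. By Lemma~\ref{lem-coord}(ii), it is a product
$$
v\Big(\sum x_Y^ia_i\Big)=\min_i\,(id+v_H(a_i)),
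$$
where $v_H$ is a weighting on $H_Y$. Denoting transforms on $H_Y$ by primes, we have
$$
S^{-e_j}f=\sum x_Y^if_i',\qquad
S^{-d_j}\theta=\sum x_Y^i\Big(\theta_i'+\Big(g_i'-d\,x_Y\frac{\theta_i'(S)}S\Big)\zeta_Y\Big).
$$
A lower bound for $v_H(\theta_i')$ is also one for $v_H(\theta_i'(S)/S)$. Hence the product $v$ is admissible exactly when $v_H$ is.

An admissible center on $Y$ therefore has $x_Y$ among its coordinates, and restricts to an admissible center on $H_Y$. Conversely, take an admissible center on $H_Y$. Lift its coordinates to functions killed by $\zeta_Y$ modulo a high power of $x_Y$, by truncating the formal lifts, and give $x_Y$ weight $d$. By Lemma~\ref{lem-coord}(i), the resulting local centers induce the product weightings, so they glue. The charts \eqref{chart} of a product center reproduce the above description on the next model.
\end{proof}

\subsection{Points without a Contact Pair}
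\begin{Lemma}\label{lem-lie}
Give the variables of $k[x_1,\dots,x_n]$ positive weights. Let $L$ be a graded Lie algebra of derivations of this ring such that:
\begin{enumerate}[(i)]
\item for each $f\ne0$, some product $Q$ of elements of $L$, possibly empty, has $Qf(0)\ne0$;
\item the elements of $L_0$ are nilpotent on each graded piece of $k[x]$.
\end{enumerate}
Then there are homogeneous coordinates $y$ with $L(y_i)\subset k[y_1,\dots,y_{i-1}]$ for all $i$.
\end{Lemma}
\begin{proof}
Assume $n>0$. The elements of $L_{\ge0}$ vanish at $0$. By the Poincar\'e--Birkhoff--Witt theorem, we can take the factors of $Q$ in $L_{<0}$. In particular $L_{<0}\ne0$.

Let $Z$ be the centralizer of $L_{<0}$ in $L$. It contains the lowest piece of $L$. If $\zeta\in Z$ vanishes at $0$, then $Q\zeta f(0)=\zeta Qf(0)=0$ for all such $Q$ and all $f$, so $\zeta=0$. Thus $Z\subset L_{<0}$. By Engel's theorem, the highest nonzero piece of $Z$ contains some $\zeta\ne0$ commuting with $L_0$.

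We claim that $\zeta$ is central. Otherwise take a homogeneous $\theta$ of least degree with $[\theta,\zeta]\ne0$. Its degree is positive. For $\xi\in L_{<0}$, minimality gives $[\xi,[\theta,\zeta]]=[[\xi,\theta],\zeta]=0$. So $[\theta,\zeta]\in Z$ has higher degree than $\zeta$, a contradiction.

The derivation $\zeta$ is locally nilpotent, and $\zeta(y_n)=1$ for a multiple $y_n$ of some variable. Its kernel is a polynomial ring in $n-1$ homogeneous variables, is stable under $L$, and contains $L(y_n)$. The image of $L$ on this ring satisfies (i) and (ii), and we conclude by induction.
\end{proof}

\begin{Proposition}\label{prop-ideal}
Let $X=\widehat X_p$. Suppose that $p\in\Sigma_c$ and that $p\notin\Sigma_b$ for $b<c$. Then there is an ideal $\fa\ne0$ contained in the ideal generated by the $P(f)$, with $P$ active and $f\in\fa$.
\end{Proposition}
\begin{proof}
If $P(1)(p)\ne0$ for an active word, take $\fa=\cO$. Assume the contrary. Discard the field letters of degree zero, keeping all the other letters. This does not affect condition (c) of Lemma~\ref{lem-words}. The proof of that lemma, applied to the remaining letters, gives a weighting $v$ with weights in $\frac1N\ZZ$.

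A word of degree zero is now active or a function, so all weights of $v$ are positive. A function letter $g$ of degree $a>0$ has $v(g)>a$, since otherwise some active word $Pg$ would be nonzero at $p$.

Let $\cN$ be the set of active words in the remaining letters. Put $\fa_0=\cO$, $\fa_{m+1}=(\cN\fa_m)$ and $\fa=\bigcap\fa_m$. This is a decreasing sequence of $\mu$-invariant ideals. Words of $\cN$ do not decrease $v$, and the weights are positive, so $\cN\fm^r\subset\fm^{r'}$ with $r'\to\infty$ as $r\to\infty$. By Chevalley's lemma, $\fa\subset\fa_{m+1}\subset(\cN\fa)+\fm^{r'}$ for large $m$. Hence $\fa\subset(\cN\fa)$.

Suppose that $\fa=0$, so that $\fa_m\to0$ in the $\fm$-adic topology. In adapted coordinates, take the homogeneous component of degree $\deg\theta$ of each field letter $\theta$. Let $L$ be the Lie algebra over $k$ which these components generate.

If $f$ is homogeneous of weight $a$, some word of degree $-a$ is nonzero on $f$ at $p$. By the remarks on function letters, the component of degree $-a$ of this word is a constant times a product of elements of $L$. This gives hypothesis (i) of Lemma~\ref{lem-lie}. The elements of $L_0$ are degree zero components of combinations of words of $\cN$. Thus $\fa_m\to0$ gives hypothesis (ii).

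Take the coordinates $y$ of that lemma, with weights $w_i$. Choose $0<u_1\ll\cdots\ll u_n$ so that $\langle u,\alpha\rangle\le u_i-1$ for the finitely many monomial fields $y^\alpha\partial/\partial y_i$ occurring in the generators of $L$. Let $v'$ be the monomial valuation with weights $w_i-\varepsilon u_i$.

All other monomials of a field letter exceed its degree by at least $1/N$. So do all monomials of a function letter of positive degree. For small $\varepsilon>0$, we get $v'(\theta)\ge\deg\theta+\varepsilon$ for field letters, and $v'(g)\ge\max(\deg g,0)$ for function letters. Condition (c) of Lemma~\ref{lem-words} therefore holds with bound $c-\varepsilon/2$, a contradiction.
\end{proof}

\section{Global Theory}\label{sect-global}
\subsection{Resolution of Marked Data}
\begin{Theorem}\label{thm-data}
Every marked datum on a space $X$ has the following properties.
\begin{itemize}
\item[(R)] There is a model $Y$ with $\Sigma(Y)=\emptyset$.
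\item[(E)] Every admissible center on an open set $V\subset X$ extends to an admissible center on some model obtained by blowing-ups outside $V$.
\end{itemize}
\end{Theorem}
\begin{proof}
The trivial weighting is admissible exactly on the components where all modules and ideals of positive mark vanish. This proves (E) for trivial centers, and the theorem for $n=0$. We assume the theorem in dimension $n-1$.

\smallskip\noindent\emph{Step 1. If each point of $\Sigma$ has a neighborhood with a contact pair, then (R) and (E) hold.}

Call an open set \emph{solvable} if (R) and (E) hold on all its models. The set $X\setminus\Sigma$ is solvable. So is an open set with a contact pair, by Lemma~\ref{lem-restrict} and induction. It suffices to show that $X$ is solvable when $X=U\cup U'$ with $U,U'$ solvable.

Let $Y$ be a model. A center given on an open set $V\supset Y_U$ can be extended by applying (E) over $U'$. Indeed, the auxiliary centers lie over the closed set $X\setminus U\subset U'$, so they are centers of the whole model.

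For general $V$, apply (E) over $U$. Each center in the resulting sequence is closed over $V\cup Y_U$, and we extend it, in its turn, as just explained. The given center is then defined over $V\cup Y_U$, and we extend it as well.

For (R), extend in the same way a sequence which empties $\Sigma$ over $U$. What remains of $\Sigma$ lies over $X\setminus U$, and we apply (R) over $U'$.

\smallskip\noindent\emph{Step 2. Let $\fa$ be an ideal, nonzero on every component, and let $e_0\ge0$. There is a model on which $\fa\cO=\beta\fb$, where $\beta$ is an exceptional monomial and $v(\fb)\le e_0$ for all admissible $v$. Its centers lie over points $p$ with $v_p(\fa)>e_0$.}

The numbers $v_p(\fa)$, for $p\in\Sigma$, lie in $\frac1N\ZZ$. They are at most $2c$ times the order of $\fa$, which is bounded by Noetherianity. Let $e$ be their maximum, and suppose that $e>e_0$.

Add $\fa$ to the datum with mark $e$. At a point $p$ of the new $\Sigma$, there are $f\in\fa$ and a word $P$ of degree $-e$ with $P(f)(p)\ne0$. The word $Pf$ is now active, so Lemma~\ref{lem-pair} and Step 1 apply. On the model given by (R), every weighting admissible for the original datum has $v(S^{-e}\fa)<e$. We repeat with $S^{-e}\fa$.

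\smallskip\noindent\emph{Step 3. Proof of (E).}

Let $(F_a)$ be a nontrivial center on $V$. Enlarging $N$, we lower $c$ to the least bound for which this center is admissible. At each point of its support, some coordinate $x_1$ then has the largest weight $w_1$ allowed for it, namely $c$ or $2c$.

Take a positive integer $e_0\in2c\ZZ$, and extend $F_{e_0}$ to an ideal $\fa$ on $X$. Since $x_1^{e_0/w_1}\in F_{e_0}$, we have $v(\fa)\le e_0$ for all admissible $v$ over $V$. Thus Step 2 does not modify $V$. After performing it, add $\fb$ with mark $e_0$. As in Step 2, the enlarged datum has contact pairs at all points of its $\Sigma$. The given center is admissible for it, and Step 1 extends it.

\smallskip\noindent\emph{Step 4. Let $Y\to X$ be any sequence of blowing-ups, with a marked datum on $Y$, and put $\widehat Y=Y\times_X\widehat X_p$. Every model of $\widehat Y$ with centers over $p$ is induced by a model of $Y$ with centers over the closure of $p$.}

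It is enough to treat one center. Each of its ideals contains a power of $\fm_p$, and so comes from the localization of $Y$ at $p$. By Lemma~\ref{lem-coord}(i), its coordinates can be replaced by functions congruent to them modulo a high power of $\fm_p$. We obtain an admissible center on the localization.

Being described by finitely many functions and inclusions, this center spreads out over a neighborhood of $p$. We extend it by the unit ideals away from the closure of $p$, and apply (E).

\smallskip\noindent\emph{Step 5. Proof of (R).}

By Lemma~\ref{lem-least}, it suffices to empty $\Sigma_{c_0}$ for the least bound $c_0$, and to repeat. If $c_0=0$, we blow up trivial centers. Otherwise we enlarge $N$ and assume that $c=c_0$.

Let $Y$ be a model and let $Z\subset X$ be the image of $\Sigma(Y)$, which is closed. By Noetherian induction, it suffices to remove from $Z$ the generic point $p$ of one of its components. The set $\Sigma(\widehat Y)$ lies over $p$. By Step 4, it is enough to prove (R) for $\widehat Y$.

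Take the ideal $\fa$ of Proposition~\ref{prop-ideal}, and apply Step 2 to its pull-back with $e_0=0$. On the resulting model, $\fb$ is contained in the ideal generated by the functions
$$
(\beta^{-1}P\beta)(\beta^{-1}f),\qquad f\in\fa,\quad P\text{ active on }\widehat X_p.
$$
We claim that $\beta^{-1}P\beta$ is a sum of active words of this model. A letter of degree $a$ on $\widehat X_p$ is $S^a$ times a sum of words, each formed by one letter of degree $a$ and letters of degree zero. This is clear for basic letters and is preserved by the two rules. Moving the exceptional monomials to the left adds, to each field $\theta$, multiples of the functions $\theta(s)/s$. These are letters of the same degree if $\theta$ is logarithmic, and regular functions if $\theta$ has degree $-2c$. The monomial left over is $S^{\deg P}$, which is regular. This proves the claim.

At a point $q\in\Sigma$ we have $v_q(\fb)=0$, so some word of degree zero is nonzero on $\fb$ at $q$. By the claim, some active word is nonzero at $q$. Lemma~\ref{lem-pair} and Step 1 finish the proof.
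\end{proof}

\subsection{Reduction to Elementary Singularities}
\begin{Corollary}\label{cor-elem}
Let $\cL$ be locally generated by a nonzero logarithmic field $\chi$, which is not the product of a boundary equation and a logarithmic field. There is a sequence of blowing-ups after which its strict transform is elementary. Each center is invariant under the current strict transform and is contained in its nonelementary set.
\end{Corollary}
\begin{proof}
Give $\cL$ the mark $1$ and take $c=2n$. Then $\Sigma$ is the nonelementary set. Indeed, $v(\chi)\ge1$ implies that $\chi$ vanishes at the point and that $\chi^m(x_i)\in\fm^2$ for $m>2c$. Conversely, if $\chi(x_i)\in(x_{i+1},\dots,x_n)+\fm^2$, the weights $w_i=n+i$ satisfy \eqref{adm}, and Lemma~\ref{lem-words} applies.

Now use (R). It remains to see that the transforms of the datum are strict transforms. In Step 5, each center is admissible with a bound $c_0$, and by Lemma~\ref{lem-pull}(ii) no smaller bound occurs on the current model. If its weighting had $v(\chi)>1$, rescaling it would give a smaller bound. So $v(\chi)=1$, and $S^{-1}\chi$ is the strict transform.
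\end{proof}

\section{Final Models}\label{sect-final}
\subsection{Final Vector Fields}
Let $\eta$ be a singular logarithmic formal field. There are coordinates of eigenfunctions of $\eta_s$ which include the boundary equations. Hence the center manifold has normal crossings with the boundary, and inherits a boundary.

\begin{Definition}
A logarithmic formal field is \emph{final} if it is zero, or is a boundary monomial times a logarithmic field $\eta$ such that either $\eta(0)\ne0$, or $\eta$ is singular and elementary and its restriction to its center manifold is final.
\end{Definition}

This property is unaffected by units and by extensions of $k$. The monomial is necessarily the largest possible, since a boundary equation times a logarithmic field is never elementary.

\begin{Lemma}\label{lem-generic}
If a field on a space is final at $q$, it is final on a dense open subset of the closure of $q$. Consequently, the generic points of the closure of the nonfinal set are nonfinal.
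\end{Lemma}
\begin{proof}
Let $A$ be the ring of a small affine open part of the closure of $q$ in a chart. The Taylor expansion has coefficients in $A$, and we may assume that the same boundary components pass through all points of $\Spec A$. We show, by induction on $n$, that a formal field over $A$ which is final over the fraction field has final specializations after one element of $A$ is inverted.

Division by the monomial commutes with specialization, and the zero and nonsingular cases are clear. In the remaining case, after shrinking, the linear part splits over $A$ into a nilpotent block and an invertible block. The center manifold is a graph whose coefficients are found degree by degree, by inverting the sum of an invertible operator and a commuting nilpotent one. It is therefore defined over $A$ and commutes with specialization. After shrinking again, so does its boundary. We apply the induction hypothesis to the restricted field.
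\end{proof}

\subsection{Center Manifolds along a Fiber}
In this subsection, $\Spec R$ is a space with $R$ complete local, and $\chi$ is a logarithmic field vanishing at the closed point $p$. We assume that the eigenvalues of $\chi$ lie in the residue field, and let $\Gamma$ be their $\QQ$-span. If $\chi_s=\sum\lambda_it_i\partial/\partial t_i$ in the Taylor expansion at $p$, put
$$
\ft=\Big\{\sum\phi(\lambda_i)\,t_i\frac{\partial}{\partial t_i}\ \Big|\ \phi\in\operatorname{Hom}(\Gamma,\QQ)\Big\}.
$$
This family does not depend on the coordinates, and is unchanged when $\chi$ is multiplied by a nonzero constant. The joint eigenvalues of $\ft$ are elements of $\Gamma$, which we call \emph{characters}.

\begin{Lemma}\label{lem-torus}
The elements of $\ft$ are Taylor expansions of vector fields on $\Spec R$. These commute with $\chi$ and preserve every $\chi$-invariant ideal of $R$.
\end{Lemma}
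\begin{proof}
Extend regular parameters $x$ to coordinates $(x,y)$. The common kernel $\kappa$ of the $\partial/\partial x_i$ is a coefficient field, $R=\kappa[[x]]$, and the $\partial/\partial y_j$ act on coefficients. After a $\kappa$-linear change, each $x_i$ is a generalized eigenvector of $\chi$ in $\fm/\fm^2$, with eigenvalue $\lambda_i$. Give $x_i$ the character $\lambda_i$, and give $\kappa$ and the $\partial/\partial y_j$ the character $0$.

Write $\chi=\sum_{m\ge0}\chi_m$, where $\chi_m$ raises the degree in $x$ by $m$. Since $\chi(p)=0$, the field $\chi_0$ is $\kappa$-linear. On fields of degree $m$ and character $\gamma$, the operator $\operatorname{ad}\chi_0$ is $\kappa$-linear with sole eigenvalue $\gamma$. This is seen separately on the fields spanned by the $\partial/\partial x_i$ and on the quotient by them. Conjugating successively by exponentials of fields of degree $1,2,\dots$, as in the Poincar\'e--Dulac theorem, we may assume that $\chi$ has character $0$. The required fields are then $\sum\phi(\lambda_i)x_i\partial/\partial x_i$.

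Let $I$ be an invariant ideal. Work modulo $\fm^r$, where $R=\bigoplus R_\gamma$, and let $I_\gamma$ be the projection of $I$ to $R_\gamma$. For $\delta\in\Gamma\subset\kappa$, the operator $\chi-\delta$ preserves $I$ and every summand. It is nilpotent on $R_\delta$. On the $\fm$-adic graded pieces of the other summands, it is $\kappa$-linear and invertible. Thus, for large $m$, the operator $Q=\prod_{\delta\ne\gamma}(\chi-\delta)^m$ kills the other summands and maps $I_\gamma$ onto itself. So $I_\gamma=Q(I)\subset I$.
\end{proof}

\begin{Proposition}\label{prop-fixed}
Let $Y\to\Spec R$ be a sequence of blowing-ups with $\chi$-invariant nontrivial centers. Then $\ft$ lifts to $Y$. Let $W$ be its zero scheme.
\begin{enumerate}[(i)]
\item At each point of $W$ over $p$, there are formal coordinates, including the boundary equations, which are eigenfunctions of $\ft$. Their characters lie in a fixed finite subset of $\Gamma$.
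\item $W$ is regular, is invariant under $\chi$, and has normal crossings with the boundary.
\item Every zero of $\chi$ over $p$ lies on $W$, and has $W$ as its center manifold.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $\nu$ be the order along the exceptional divisor of one of the blowing-ups. The ideals $\{\nu\ge a\}$ of $R$ are $\chi$-invariant. By Lemma~\ref{lem-torus}, $\nu(\sigma(f)/f)\ge0$ for $\sigma\in\ft$ and nonzero $f\in R$. The same then holds on the fraction field. It also holds for homogeneous functions on graded charts, since a power of such a function lies in the fraction field. Hence each center is $\ft$-invariant, and $\ft$ lifts.

Let $\sigma\in\ft\otimes k$ correspond to the inclusion $\Gamma\subset k$. We prove (i), together with the following statement, by induction on the number of blowing-ups: at each zero of $\chi$ over $p$, the family $\ft$ vanishes and $\sigma=\chi_s$. Both hold on $\Spec R$.

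Let $q'$ lie over a point $q$ of the last center. If $\ft$ or $\chi$ vanishes at $q'$, it vanishes at $q$. By Lemma~\ref{lem-coord}, we can then take adapted coordinates $x_i$ at $q$ with characters $\lambda_i$. In the chart \eqref{chart}, the coordinates $s$ and $x_i'$ have characters
\begin{equation}\label{chars}
\lambda_r/\omega_r\qquad\text{and}\qquad\lambda_i-\omega_i\lambda_r/\omega_r.
\end{equation}
So $\ft$ vanishes at $q'$ exactly when all $x_i'$ of nonzero character vanish there, and the same holds for $\sigma$. This gives (i).

Suppose that $\chi(q')=0$. Regard $s$ and all $x_i'=s^{-\omega_i}x_i$ as independent variables, and lift $\chi$ and $\sigma$ so that they kill $s$. The blowing-up is a quotient of an open part of this space by $\mathbb G_m$. The point $q'$ corresponds to an orbit in the affine space $V$ with coordinates $x_i'$, $\omega_i>0$.

On each graded piece of $k[V]$, the Jordan decomposition of $\chi$ is $\sigma+(\chi-\sigma)$. Both terms therefore preserve the ideal of the orbit, and so $\sigma(q')=0$. The graded pieces of the ring of the orbit closure have dimension at most one, so $\chi-\sigma$ vanishes on the orbit. Its linear part there is nilpotent: it kills $s$, is nilpotent modulo $s$ on the coordinates of weight zero, and is locally nilpotent on $k[V]$. Its linear part at $q'$ is thus nilpotent. Since $[\sigma,\chi]=0$, we get $\sigma=\chi_s$ at $q'$.

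This proves (i) and (iii). Assertion (ii) follows from (i) and $[\ft,\chi]=0$, because every point of $Y$ specializes to a point over $p$.
\end{proof}

\subsection{Reduction to Final Vector Fields}
The next theorem applies in particular to smooth varieties over any field of characteristic zero.

\begin{Theorem}\label{thm-final}
Let $X$ be a space and let $\cL$ be locally generated by one logarithmic field $\chi$. There is a finite sequence of blowing-ups after which the pull-back of $\chi$ is final at every point. The centers are invariant under the pull-back and lie over the closure of the nonfinal set.
\end{Theorem}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Generic points of $X$ are final, so the centers will be nontrivial. We ignore the components where $\chi=0$. Dividing by a boundary monomial and applying Corollary~\ref{cor-elem}, we may assume that $\chi$ is elementary on $X$.

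\smallskip\noindent\emph{Step 1. Localization.}
Let $Y\to X$ be a sequence of invariant blowing-ups, initially the identity. Let $Z\subset X$ be the image of the closure of the nonfinal set of $Y$, and let $p$ be the generic point of a component of $Z$.

It suffices to make $\chi$ final on $\widehat Y=Y\times_X\widehat X_p$ by invariant blowing-ups over $p$. Indeed, Step 4 of Theorem~\ref{thm-data}, applied to $\cL$ with mark $0$ and a large bound, realizes them by invariant blowing-ups of $Y$ over $Z$. By Lemma~\ref{lem-generic}, the new set $Z$ does not contain $p$. We conclude by Noetherian induction.

All points of $\widehat Y$ not over $p$ are final. If $\chi(p)\ne0$, then $\chi$ has no zero on $\widehat Y$, so we assume that $\chi(p)=0$. Take a homogeneous generator $\chi$, and a connected finite \'etale Galois cover $\Spec R\to\widehat X_p$, dominating the graded chart, whose residue field contains the eigenvalues. The Galois group multiplies $\chi$ by roots of unity, so it preserves $\ft$. The scheme $W$ of Proposition~\ref{prop-fixed} therefore descends to $\widehat Y$, and to all further invariant blowing-ups.

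Since $\chi$ is elementary, $\ft\ne0$, and the components of $W$ have dimension less than $n$. By Proposition~\ref{prop-fixed}(iii), it suffices to make $\chi|_W$ final.

\smallskip\noindent\emph{Step 2. The field $\chi|_W$ is final at each point $q$ not over $p$.}
We may assume that $\chi(q)=0$. Then $q$ specializes to a zero over $p$, where $\chi$ acts invertibly on the conormal space of $W$. It therefore does so at $q$. Hence the center manifold of $\chi$ at $q$ lies in $W$. Either it equals $W$, or $\chi|_W$ is elementary and has the same center manifold, with the same boundary. In both cases the assertion follows because $\chi$ is final at $q$.

\smallskip\noindent\emph{Step 3. Treatment of one component.}
Let $W'$ be a connected component of $W$, and let $D_1,\dots,D_h$ be the boundary components containing it. Put
$$
\operatorname{inv}(W')=(n-h,\ \dim W').
$$
At any point of $W'$ over $p$, the number $h$ counts the boundary equations of nonzero character, and $\dim W'$ counts the coordinates of character zero.

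By induction and Step 2, a sequence of invariant blowing-ups of $W'$ over $p$ makes $\chi|_{W'}$ final. We lift them to the ambient space one at a time.

Let $(J_a)$ be the first center, rescaled so that its weights $\omega_i$ are integers and $\ell=1$. Choose integers $\max\omega_i\le b<b_1<\cdots<b_h$. Let $(F_a)$ be the multiplicative filtration generated by the ideal of $D_j$ in degree $b_j$, the ideal of $W'$ in degree $b$, and the preimages of the $J_a$ in degrees $a\le b$. It is $\chi$-invariant. It is a center, with three kinds of coordinates:
\begin{itemize}
\item lifts $x_i$ of the coordinates of $J$, of weight $\omega_i$;
\item equations $s_j$ of the $D_j$, of weight $b_j$;
\item further equations $y_l$ of $W'$, of weight $b$.
\end{itemize}
The strict transform of $W'$ is the blowing-up of $J$.

At a point of the center, we can take formal coordinates of these kinds which are eigenfunctions of $\ft$. The $x_i$ have character zero, and the others have nonzero characters. Only finitely many characters occur. So we can choose $b,b_1,\dots,b_h$ so that no ratio of two distinct ones among them is a ratio of two nonzero characters.

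By \eqref{chars}, at a point of the new $W$ in the exceptional divisor, all the nonzero homogeneous coordinates have the same ratio of character to weight. There are thus three cases.
\begin{enumerate}[(1)]
\item Only coordinates $x_i$ are nonzero. The point lies on the strict transform of $W'$.
\item Only coordinates $y_l$ are nonzero. Then $s$ and the transforms of all the $s_j$ have nonzero characters. The component through the point lies in at least $h+1$ boundary components.
\item Only one coordinate $s_j$ is nonzero. Then $s$ and the transforms of the other $h-1$ equations have nonzero characters. The only coordinates of character zero are the $x_i$ with $\omega_i=0$. The component lies in at least $h$ boundary components, and has dimension less than $\dim W'$.
\end{enumerate}
So each new component has a lexicographically smaller invariant than $W'$. The strict transform of $W'$ keeps its invariant, and the other components are untouched. We continue with the next center on the strict transform.

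\smallskip\noindent\emph{Step 4. Termination.}
Consider the finite list of the invariants of those components on which the restriction of $\chi$ is not final. Step 3 replaces one entry by finitely many smaller ones. As the invariants range over a finite totally ordered set, this can be repeated only finitely often.
\end{proof}

\subsection{Proof of the Main Theorem}\label{subsect-real}
We use Grauert's embedding theorem and Cartan's Theorems A and B for coherent sheaves on $M$ \cite{G,Ca}. We also use Frisch's theorem \cite{F} that the germs of analytic functions along a compact semianalytic set form a Noetherian ring.

\smallskip\noindent\emph{The space attached to a compact set.}
Let $K\subset M$ be compact and semianalytic. Let $A_K$ be the localization of $\cO(M)$ at the functions without zeros on $K$.

This ring is Noetherian. Indeed, by Frisch's theorem, an ideal $I\subset\cO(M)$ contains $f_1,\dots,f_r$ which generate it along $K$. For $f\in I$, Theorem A gives a section $g$ of the sheaf $((f_1,\dots,f_r):f)$ without zeros on $K$, namely a sum of squares. By Theorem B, $gf\in(f_1,\dots,f_r)\cO(M)$.

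Sums of squares also show that the maximal ideals of $A_K$ are the points of $K$. By Theorem B, the completions there are the rings $\RR[[x_1,\dots,x_n]]$. By Theorem A and the Jacobian criterion, the global analytic fields make $X_K=\Spec A_K$ a space of dimension $n$, with empty boundary.

\smallskip\noindent\emph{Real blowing-ups.}
A sequence of blowing-ups of $X_K$ induces a sequence of real weighted blowing-ups over the interior of $K$. To see this, suppose that a manifold with corners maps to the current stack, so that coordinates pull back to coordinates and $D$ pulls back to the boundary. A center pulls back to a filtration which is locally monomial in coordinates compatible with the corners. These coordinate systems form a weighted trivialization atlas in the sense of \cite[\S2]{P}, and define a real blowing-up with weights $\omega_i$.

Its directional charts $x_r=\pm\tau^{\omega_r}$ are real forms of \eqref{chart}. So it maps to the next stack in the same way, and the Taylor expansions agree. Corollary~\ref{cor-elem} now gives the last assertion of the Main Theorem.

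\smallskip\noindent\emph{Exhaustion.}
Exhaust $M$ by compact semianalytic sets $K_i$, each in the interior of the next. Apply Theorem~\ref{thm-final} to $X_{K_1}$. Suppose that we have a sequence making $\chi$ final over $X_{K_i}$, with invariant centers over the zeros of $\chi$.

Since $X_{K_i}$ is a localization of $X_{K_{i+1}}$, the sequence spreads out to an open subset, which we may take to contain $\{\chi\ne0\}$. By (E), applied with mark $0$, it extends to an invariant sequence over $X_{K_{i+1}}$. By Lemma~\ref{lem-generic}, the closure of the nonfinal set has no point over $X_{K_i}$. So Theorem~\ref{thm-final} completes the sequence without changing it over $K_i$. The associated real manifolds glue to a proper map onto $M$ satisfying (a).

\smallskip\noindent\emph{The normal form.}
Finally, blow up each boundary component with weight two, that is, put $s=\tau^2$. In coordinates of eigenfunctions, this halves the eigenvalue of $s$ and keeps the linear part of the nilpotent part nilpotent. It induces the corresponding substitution on each center manifold. By induction, the field remains final, and all the monomials which occur become squares. The restriction of an elementary singular field to its center manifold is not elementary, so it is now zero or divisible by a nontrivial square. In particular, it has order at least two.

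It remains to choose real formal coordinates for the strict transform $\eta$, by induction on the dimension. If $\eta$ is nonsingular, take a flow box in which the boundary equations are first integrals.

Otherwise, take real coordinates, including the boundary equations, in which $\eta_s$ is linear. Group them according to the real parts of the eigenvalues, with $x_0$ corresponding to the eigenvalue zero. Apply the induction hypothesis on $W_0$, and perform the resulting change of the variables $x_0$. This change commutes with $\eta_s$. We obtain (i), (ii) and (iv) of Definition~\ref{def-model}.

The zero set of $\eta$ lies in $W_0$. It is either $W_0$, or the union of the zero set of the monomial and that of the model on $W_0$. This gives (iii), and completes the proof. \qed

\end{document}
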